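\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\nP}{\mathbb{P}}
\newcommand{\nA}{\mathbb{A}}
\newcommand{\nR}{\mathbb{R}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\hb}{\widehat{\beta}}
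\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title[Secant varieties of general curves]{The Cohen--Macaulay threshold for secant varieties of general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ein, Niu and Park proved that the $k$-th secant variety of a curve of genus $g$ and degree at least $2g+2k+1$ is projectively normal, arithmetically Cohen--Macaulay and Du Bois. For fixed $k$ and large $g$, we find the optimal bound for a general line bundle on a general curve. It is $g+(\lambda_{k+2}+o(1))\sqrt{2g}$, where $\lambda_n$ is the largest zero of the $n$-th Hermite polynomial. Above this degree the secant variety has all three properties, and we count its equations of degree $k+2$. Below it there are no such equations and the secant variety is not arithmetically Cohen--Macaulay. We also determine the non-normal locus between consecutive thresholds.
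\end{abstract}

\maketitle

\section{Introduction}

\noindent The ground field $\Bbbk$ is algebraically closed of characteristic zero. Consider a nonsingular projective curve of genus $g$ embedded by a complete linear system,
$$
C\subseteq \nP^r=\nP(H^0(L)),
$$
and its \emph{$k$-th secant variety} $\Sigma_k=\Sigma_k(C,L)$, which is swept out by the spans of the effective divisors of degree $k+1$. Suppose that $\deg L\geq 2g+2k+1$. Following work of Sidman--Vermeire \cite{SV}, Ullery \cite{Ullery} and Chou--Song \cite{CS} on $\Sigma_1$, Ein--Niu--Park \cite{ENP,ENP2} proved that the affine cone $\hS_k$ over $\Sigma_k$ is normal, Cohen--Macaulay and Du Bois. For $k=0$ this contains Castelnuovo's theorem on normal generation.

That bound is optimal if all pairs $(C,L)$ are allowed, but for $k=0$ a general pair does far better. By the maximal rank theorem of Ballico--Ellia \cite{BE}, which Larson \cite{Larson} extended to special line bundles, a general line bundle of degree $g+r$ on a general curve is normally generated exactly when $g\leq\binom r2$. In this paper we find the corresponding threshold for every secant variety.

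\medskip

The answer is given by the Hermite polynomials
$$
\sum_{n\geq 0}\He_n(x)\frac{z^n}{n!}=e^{xz-z^2/2}.
$$
Let $\lambda_n$ be the largest zero of $\He_n$, so that $\lambda_1=0$, $\lambda_2=1$, $\lambda_3=\sqrt3$ and $\lambda_4=\sqrt{3+\sqrt6}$. Fix $k\geq0$ and $\eps>0$, and let $g$ be large. Let $(C,L)$ be general with $\deg L=g+r$ and $r\geq 4k+3$, and put
$$
\rho:=r/\sqrt{2g}.
$$
Our main result (see Theorem \ref{thm:main}) is the following dichotomy.
\begin{enumerate}
\item \emph{If $\rho\geq\lambda_{k+2}+\eps$, then $\hS_k$ is normal, Cohen--Macaulay and Du Bois, and $\Sigma_k$ has an explicit positive number of equations of degree $k+2$.}
\item \emph{If $\rho\leq\lambda_{k+2}-\eps$, then $\hS_k$ is not Cohen--Macaulay, and $\Sigma_k$ has no equation of degree $k+2$.}
\end{enumerate}
For instance, the variety of secant lines becomes arithmetically Cohen--Macaulay in degree about $g+\sqrt{6g}$.

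\medskip

We also describe how the singularities worsen as the degree drops (see Theorem \ref{thm:locus}). If $\lambda_j+\eps\leq\rho\leq\lambda_{j+1}-\eps$ with $1\leq j\leq k+1$, then the non-normal locus and the non-Cohen--Macaulay locus of $\hS_k$ are both equal to $\hS_{k-j}$, where $\hS_{-1}$ is the vertex. Thus $\Sigma_k$ loses projective normality at $\lambda_{k+2}$, and for $k\geq1$ it loses normality at $\lambda_{k+1}$. Both losses occur while $L$ still separates about $r/2$ points, so they are not caused by degenerate $(2k+2)$-secant planes.

These results are asymptotic. We give no effective lower bound for $g$, and the dichotomy leaves open the degrees with $|\rho-\lambda_{k+2}|<\eps$.

\medskip

The passage from vanishing theorems on symmetric products to singularities follows \cite{Ullery,ENP,ENP2}. In particular, we use the induction through tangent cones from \cite[Section 3]{ENP2}. The new ingredient is a vanishing theorem for secant sheaves in degree $g+O(\sqrt g)$ (see Theorem \ref{thm:vanishing}). As is customary for maximal rank problems, we degenerate $C$ to a rational normal curve with $g$ secant lines. This leads to an interpolation problem on $(\nP^1)^n$, in which the same $g$ pairs of points impose conditions on every pair of coordinates (see Theorem \ref{thm:postulation}).

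If different pairs of coordinates carried independent conditions, that problem would be governed by the matching polynomial of the complete graph, which is $\He_n$ \cite{HL}. This mechanism is known from the quantum Lov\'asz local lemma \cite{SMLM,HLSZ}. Our Lemma \ref{lem:independent} adapts the specialization argument of He--Li--Sun--Zhang \cite{HLSZ}, in the form of Hirschowitz's m\'ethode d'Horace \cite{Hirschowitz}. We reduce to independent conditions by a toric degeneration whose components are fibered over Losev--Manin spaces.

\section{Symmetric products and secant bundles}\label{sec:prelim}

\noindent This section fixes notation, mostly that of \cite{ENP,ENP2}, and checks that the geometry used there does not depend on the degree of $L$. We write $H^{>0}$ for the sum of the cohomology (or hypercohomology) groups in positive degrees.

Let $C_m$ be the $m$-th symmetric product of $C$, with $C_0$ a point. Let $\sigma_m\colon C\times C_{m-1}\to C_m$ be the addition map, let $D_m\subseteq C\times C_m$ be the universal divisor, and put $X_p:=p+C_{m-1}\subseteq C_m$. A line bundle $L$ gives the secant sheaf $E_{m,L}:=\sigma_{m,*}(L\boxtimes\sO)$, the descent $T_m(L)$ of $L^{\boxtimes m}$, and the line bundle
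$$
A_{m,L}:=\det E_{m,L}\otimes\det E_{m,\sO_C},
$$
which is $T_m(L)$ twisted down by the divisor of nonreduced subschemes.

We call $L$ \emph{$m$-nonspecial} if $H^1(L(-\xi))=0$ for all $\xi\in C_m$. In this case $H^0(L)\otimes\sO\to E_{m,L}$ is surjective, and $M_{m,L}$ denotes its kernel. A general $L$ of degree $g+r$ is $m$-nonspecial if $r\geq 2m-1$. Indeed, the bundles $\omega_C(\xi-\eta)$ of that degree, with $\xi\in C_m$ and $\eta$ effective, depend on at most $g-2+2m-r$ parameters.

We shall use the standard identities (cf.\ \cite[Section 3]{ENP})
\begin{equation}\label{eq:identities}
\begin{gathered}
\sigma_m^*A_{m,L}=(L\boxtimes A_{m-1,L})(-2D_{m-1}),\qquad A_{m,L}(-X_p)=A_{m,L(-p)},\\
A_{m,L}|_{X_p}=A_{m-1,L(-2p)},\qquad M_{m,L}|_{X_p}=M_{m-1,L(-p)},
\end{gathered}
\end{equation}
and the exact sequences
\begin{gather}
0\longrightarrow E_{m-1,L(-p)}\longrightarrow E_{m,L}|_{X_p}\longrightarrow\sO_{X_p}\longrightarrow0,\label{eq:E}\\
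0\longrightarrow M_{m,L(-p)}\longrightarrow M_{m,L}\longrightarrow\sO(-X_p)\longrightarrow0.\label{eq:M}
\end{gather}
In the last one, $L(-p)$ is assumed to be $m$-nonspecial.

\begin{lemma}\label{lem:A}
Let $L$ be $m$-nonspecial.
\begin{enumerate}
\item No nonzero form of degree at most $m$ vanishes on $\Sigma_{m-1}$. The forms of degree $m+1$ vanishing on $\Sigma_{m-1}$ are the sections of $A_{m+1,L}$.
\item $H^i(A_{m+1,L})$ is a direct summand of $H^i(M_{m,L}\otimes A_{m,L})$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sections of $A_{m+1,L}$ are the symmetric tensors in $H^0(L)^{\otimes(m+1)}$ that vanish on the diagonals of $C^{m+1}$. So (1) follows by expanding a form evaluated at $t_1p_1+\dots+t_mp_m$ in the $t_a$. For (2), note that
$$
H^i(M_{m,L}\otimes A_{m,L})=H^i\big((L\boxtimes A_{m,L})(-D_m)\big)=H^i\big(A_{m+1,L}\otimes\sigma_{m+1,*}\sO(D_m)\big).
$$
Since $D_m$ is the ramification divisor of $\sigma_{m+1}$, the sheaf $\sigma_{m+1,*}\sO(D_m)$ is dual to $\sigma_{m+1,*}\sO$. It therefore has $\sO$ as a direct summand.
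\end{proof}

For the rest of this section, $L$ is $(2k+2)$-nonspecial. Let $B=\nP(E_{k+1,L})$ be the secant bundle, with its map $\beta\colon B\to\Sigma_k$. Its affine version is
$$
\hB=\hB^k:=\{(D,v)\mid D\in C_{k+1},\ v\in H^0(L|_D)^*\},\qquad \hb\colon\hB\longrightarrow\hS_k\subseteq H^0(L)^*.
$$
Both projections to $C_{k+1}$ are denoted by $\pi$. Let $\hZ\subseteq\hB$ be the prime divisor where $v$ factors through a proper subscheme of $D$, and let $Z\subseteq B$ be its projectivization. The determinant of the pairing $(a,s)\mapsto v(as)$ on $H^0(\sO_D)\times H^0(L|_D)$ is an equation
$$
\zeta_{k+1,L}\in H^0(C_{k+1},S^{k+1}E_{k+1,L}\otimes A_{k+1,L}^{-1})
$$
of $\hZ$. Over a reduced $D$ it is the product of the coordinates of $v$, and it is nonzero on every fiber of $\pi$. Hence
$$
\sO_B(-Z)=\sO_B(-k-1)\otimes\pi^*A_{k+1,L}\quad\text{and}\quad\omega_B(Z)=\pi^*T_{k+1}(\omega_C).
$$
Define
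$$
R_k(L):=\bigoplus_{\ell\geq0}H^0(S^\ell E_{k+1,L}),\qquad Q_k(L):=\bigoplus_{\ell\geq k+1}H^0(S^{\ell-k-1}E_{k+1,L}\otimes A_{k+1,L}),
$$
and $R_{-1}(L):=\Bbbk$. Then $R_k(L)$ is the ring of functions on $\hB$, which is a normal domain, and $Q_k(L)$ is the ideal of functions vanishing on $\hZ$. Since $\hB^{k-1}\times C$ maps onto $\hZ$, there is an exact sequence
\begin{equation}\label{eq:QR}
0\longrightarrow Q_k(L)\longrightarrow R_k(L)\longrightarrow R_{k-1}(L).
\end{equation}

The next lemma goes back to Bertram \cite{Bertram} and \cite{ENP}. We include a proof under our hypothesis.

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item Each $v\in\hS_k$ lies in the span of a unique minimal effective divisor $\xi$. Put $i=\deg\xi$ and $j=k+1-i$. The scheme-theoretic fiber $F=\hb^{-1}(v)$ is $\xi+C_j$, and
$$
N^*_{F/\hB}\cong\sO_F^{\oplus2i}\oplus E_{j,L(-2\xi)}.
$$
In particular, $\hZ$ is the preimage of $\hS_{k-1}$, and $\hb$ is an isomorphism outside $\hZ$.
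\item The pairs $(\hB,\hZ)$ and $(B,Z)$ are log canonical. In particular, $\hZ$ and $Z$ are Du Bois.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The spans of two divisors of degree at most $k+1$ meet in the span of their greatest common divisor. This gives $\xi$, and it gives $F$ as a set. A linear form $s\in H^0(L)$ kills the image of $d\hb$ at $(D,v)$ if and only if $s|_D=0$ and $v(s\varphi)=0$ for all $\varphi\in T_DC_{k+1}=H^0(\sO_D(D))$. By minimality of $\xi$, this means that $s$ vanishes on $D+\xi$. So $d\hb$ has rank $k+1+i$ along $F$, which is the codimension of $F$. Hence the fiber is reduced, and its conormal space at $D=\xi+D'$ is $H^0(L|_{2\xi+D'})$. A complement of $H^0(L(-2\xi))$ in $H^0(L)$ gives the splitting.

(2) \'Etale locally on $C_{k+1}$, the divisor $D$ is given by a monic polynomial $f$ of degree $k+1$, and $v$ is the residue pairing with $h/f$, where $\deg h\leq k$. Then $\hZ$ is defined by the resultant of $f$ and $f+h$. Pass to the finite cover whose coordinates are the roots $x_a$ of $f$ and $y_b$ of $f+h$. By Cauchy's identity, a generator of $\omega_{\hB}(\hZ)$ pulls back to
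$$
\pm\det\big((x_a-y_b)^{-1}\big)\,dx\wedge dy.
$$
Each term of this determinant is a form with simple poles along a normal crossing divisor. The sum therefore has at most a simple pole along any divisor over the cover, and the same holds downstairs. The last assertion is \cite[Theorem 1.4]{KK}.
\end{proof}

Keep this notation and assume $j\geq1$. Let $\Lambda_v$ be the completion at $v$ of $\hb_*\sO_{\hB}$, which is the normalization of $\sO_{\hS_k}$. By the formal function theorem, $\Lambda_v=\varprojlim H^0(\sO_{\hB}/I_F^\ell)$. Filtering by the order of vanishing along $F$, we obtain maps
\begin{equation}\label{eq:gr}
\Sym H^0(L)\longrightarrow\operatorname{gr}\Lambda_v\subseteq\bigoplus_\ell H^0(F,S^\ell N^*_{F/\hB})=R_{j-1}(L(-2\xi))[t_1,\dots,t_{2i}].
\end{equation}
The composite is obtained from $\Sym H^0(L(-2\xi))\to R_{j-1}(L(-2\xi))$ by adjoining the variables $t_a$. We need the tangent cone theorem of \cite[Section 3]{ENP2} in the following form.

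\begin{lemma}\label{lem:cone}
If $R_{j-1}(L(-2\xi))$ is generated in degree one and is Cohen--Macaulay, then $\hS_k$ is normal and Cohen--Macaulay at $v$.
\end{lemma}

\begin{proof}
The composite \eqref{eq:gr} is surjective. By completeness, the ring of power series at $v$ maps onto $\Lambda_v$, and the powers of its maximal ideal map onto the steps of the filtration. So $\hS_k$ is normal at $v$, and the associated graded ring of its local ring is Cohen--Macaulay. The local ring is then Cohen--Macaulay too.
\end{proof}

\section{Postulation on products of lines}\label{sec:postulation}

\noindent Here we solve the interpolation problem in which the numbers $\lambda_n$ appear. Let $(x_1,y_1),\dots,(x_g,y_g)$ be general pairs of points of $\nA^1$. On $(\nP^1)^n$, with coordinates $z_1,\dots,z_n$, consider
$$
W_n:=\bigcup_{j=1}^g\ \bigcup_{a\neq b}\{z_a=x_j,\ z_b=y_j\}
$$
and its radical ideal sheaf $\sI_n$. For sections $s,s'$ of line bundles $\sL,\sL'$, write
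$$
K(s,s'):=\big[\sL^{-1}\otimes\sL'^{-1}\longrightarrow\sL^{-1}\oplus\sL'^{-1}\big]
$$
for the truncated Koszul complex, placed in degrees $-1$ and $0$. It resolves the ideal $(s,s')$ if $s,s'$ is a regular sequence at each common zero. Put $\Phi(c):=\prod_a(z_a-c)$. Locally, the ideals $(\Phi(x_j),\Phi(y_j))$ are squarefree monomial complete intersections in disjoint sets of variables. Therefore
\begin{equation}\label{eq:koszul}
\sI_n=\prod_{j=1}^g\big(\Phi(x_j),\Phi(y_j)\big)\simeq\bigotimes_{j=1}^gK\big(\Phi(x_j),\Phi(y_j)\big).
\end{equation}

We begin with matching polynomials \cite{HL}. For $w\in\nR^p$ and $J\subseteq\{1,\dots,p\}$, let $\mu_J(w)$ be the sum, over all sets $\mathfrak M$ of disjoint pairs in $J$, of $(-1)^{|\mathfrak M|}$ times the product of the unmatched $w_a$, $a\in J$. Then
\begin{equation}\label{eq:HL}
\mu_J=w_b\,\mu_{J\setminus b}-\sum_{a\in J\setminus b}\mu_{J\setminus\{a,b\}}\qquad\text{for }b\in J.
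\end{equation}
Call $w$ \emph{admissible} if $\mu_J(w)>0$ for all $J$. We have $\mu_J(x,\dots,x)=\He_{|J|}(x)$, and the zeros of consecutive Hermite polynomials interlace. So $(x,\dots,x)\in\nR^p$ is admissible if and only if $x>\lambda_p$. We write $\be_b$ for the standard basis vectors.

\begin{lemma}\label{lem:matching}
Let $w'\in\nR^{p-1}$ be admissible. Put $I=\{1,\dots,p-1\}$ and $\gamma_b=\mu_I(w')/\mu_{I\setminus b}(w')$. Then $w'-\gamma\be_b$ is admissible if and only if $\gamma<\gamma_b$, and $(w',w_p)$ is admissible if and only if $w_p>\sum_b1/\gamma_b$.
\end{lemma}

\begin{proof}
Put $\gamma(J,b)=\mu_J/\mu_{J\setminus b}$ for $b\in J\subseteq I$. By \eqref{eq:HL},
$$
\gamma(J,b)=w_b-\sum_{a\in J\setminus b}1/\gamma(J\setminus b,a).
$$
By induction, $\gamma(J,b)$ does not increase when $J$ is enlarged. Both claims now follow, because $\mu_J(w'-\gamma\be_b)=\mu_J-\gamma\mu_{J\setminus b}$ for $b\in J$, and $\mu_{J\cup p}/\mu_J=w_p-\sum_{b\in J}1/\gamma(J,b)$.
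\end{proof}

A \emph{marked chain} is a chain $Y$ of smooth rational curves with finitely many morphisms $u_a\colon Y\to\nP^1$, such that on every component each $u_a$ is nonconstant or identically $0$ or $\infty$. It carries the line bundle $\sO_Y(1):=\bigotimes_au_a^*\sO(1)$ and the sections $\Phi_Y(c):=\prod_a(u_a-c)$ for $c\in\Bbbk^*$. These sections have finite zero schemes, which are disjoint for general values of $c$. Moreover, $H^1(\sO_Y(e))=0$ for $e\geq0$.

A \emph{configuration} $P$ consists of a finite list $P_{ij}$ of points of $(\Bbbk^*)^2$ for each $1\leq i<j\leq p$. On a product $Y_1\times\dots\times Y_p$ of marked chains it defines the complex
$$
\sG_P:=\bigotimes_{i<j}\ \bigotimes_{(c,c')\in P_{ij}}K\big(\Phi_{Y_i}(c),\Phi_{Y_j}(c')\big).
$$
In contrast with \eqref{eq:koszul}, different pairs of factors carry independent points.

\begin{lemma}\label{lem:independent}
Fix $w\in\nR^p$ and $\eta>0$, and let $N$ be large in terms of $w$ and $\eta$.
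\begin{enumerate}
\item Suppose that $w$ is admissible and $e_i\geq w_iN$ for all $i$. For any marked chains and a general $P$ with $|P_{ij}|\leq N^2$, one has $H^{>0}(\sG_P(e_1,\dots,e_p))=0$.
\item Suppose that $w$ is not admissible, and let $P$ be general with $|P_{ij}|=N^2$. Let $f(u_1,\dots,u_p)$ be a polynomial of degree at most $(w_i-\eta)N$ in each $u_i$. If $f$ vanishes whenever $(u_i,u_j)\in P_{ij}$ for some $i<j$, then $f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both conclusions are open conditions on $P$, so we may specialize $P$. We use induction on $p$, the case $p=0$ being trivial. Write $w=(w',w_p)$, and let $P'$ consist of the lists not involving $p$.

(1) By Lemma \ref{lem:matching}, we can choose $0<\gamma_b'<\gamma_b$ with $\sum1/\gamma_b'<w_p$. Divide each $P_{bp}$ into groups of at most $\gamma_b'N$ points. For large $N$ this can be done with $t\leq w_pN$ groups in total. Make the second coordinate $c'$ constant on each group, and keep everything else general. The factors of $\sG_P$ involving $p$ then resolve an ideal sheaf $\sI$, which fits into
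$$
0\longrightarrow\sO(-t\be_p)\longrightarrow\sI\longrightarrow\bigoplus_{\text{groups}}\sO_{\{\Phi_{Y_p}(c')=0\}}(-s\be_b)\longrightarrow0.
$$
Here $s$ is the size of the group and $P_{bp}$ is the list containing it. Tensor with $\sG_{P'}(e_1,\dots,e_p)$ and use the K\"unneth formula. The left term has no higher cohomology, by induction for $w'$ and because $e_p\geq t$. The right term has none, by induction for the admissible vectors $w'-\gamma_b'\be_b$.

(2) If $w'$ is not admissible, fix $u_p$ and apply induction. Otherwise $w_p\leq\sum1/\gamma_b$. Select $\lfloor N/\gamma_b\rfloor$ disjoint groups of size $\lfloor\gamma_bN\rfloor$ in each $P_{bp}$, and specialize as before. On the hyperplane $u_p=c'$ of such a group, $f$ is divisible by $\lfloor\gamma_bN\rfloor$ general linear polynomials in $u_b$. The quotient still satisfies the conditions given by $P'$. It is zero by induction for $w'-\gamma_b\be_b$ and $\eta/2$. The number of these hyperplanes is at least $w_pN-p$, which exceeds the degree of $f$ in $u_p$. Thus $f=0$.
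\end{proof}

Next, we need one configuration that works for all members of a family.

\begin{lemma}\label{lem:family}
Let $T$ be a projective variety. Let $q\colon V\to T$ be a fiber product of $p\leq n$ flat families of marked chains, such that $\sO_V(1):=\sO_V(1,\dots,1)$ is $q$-ample. Fix a coherent sheaf $\sN$ on $V$ and a number $x>\lambda_n$. If $N$ is large, $t=\lceil xN\rceil$, and $P$ is general with $|P_{ij}|\leq N^2$, then
$$
R^iq_*(\sN\otimes\sG_P(t))=0\quad\text{for }i>0.
$$
\end{lemma}

\begin{proof}
Resolve $\sN$ on the left by sums of sheaves $\sO_V(-c)\otimes q^*\sL$, with $\sL$ a line bundle. The complex $\sG_P$ consists of vector bundles in degrees $\leq0$, and the fibers $V_y$ have dimension $p$. So only the first $p$ terms of the resolution matter. It thus suffices to show, for a fixed $c$, that a general $P$ satisfies $H^{>0}(V_y,\sG_P(t-c))=0$ for \emph{all} $y\in T$.

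Suppose not, and put $h=\dim T$. The pairs $(y,P)$ for which the vanishing fails form a closed set that dominates the space of configurations. So for some $y$, the bad configurations contain an irreducible set $\mathcal B$ of codimension at most $h$. Choose a transcendence basis of $\Bbbk(\mathcal B)$ among the coordinates. We see that a general $P\in\mathcal B$ consists of a general configuration $P^\circ$ and at most $h$ further points.

The further points contribute a complex in degrees $\leq0$ whose terms are sums of line bundles $\sO(-a_1,\dots,-a_p)$ with $0\leq a_i\leq h$. Fix $x'$ with $\lambda_n<x'<x$. For large $N$ we have $t-c-h\geq x'N$. Lemma \ref{lem:independent}(1), applied to $P^\circ$, now shows that $P$ is not bad. This is a contradiction.
\end{proof}

We can now return to $W_n$.

\begin{theorem}\label{thm:postulation}
Fix $n\geq1$ and $\eps>0$, and let $g$ be large.
\begin{enumerate}
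\item $H^{>0}(\sI_n(e_1,\dots,e_n))=0$ if $e_a\geq(\lambda_n+\eps)\sqrt{2g}$ for all $a$.
\item $H^0(\sI_n(e,\dots,e))=0$ if $e\leq(\lambda_n-\eps)\sqrt{2g}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) \emph{Step 1: a toric degeneration.} Let $s\geq1$ be an integer. Subdivide $\nR^n$ into the common domains of linearity of the functions
$$
\min(v_a,i)\quad(0\leq i\leq s+1),\qquad\min(v_a+v_b,\ v_a,\ v_b,\ s+1)\quad(a<b).
$$
The vertices of this subdivision are the points of $\{0,\dots,s+1\}^n$. Indeed, if some coordinate has another value, then all the functions remain affine when the coordinates with that value are moved together slightly.

The fan over this subdivision defines a toric variety $\mathcal Y$ with a flat projective morphism $\tau\colon\mathcal Y\to\nA^1$. The fibers over $\tau\neq0$ are $(\nP^1)^n$, since the recession fan consists of the orthants. The fiber $\mathcal Y_0$ is reduced, since the vertices are integral, and it has one component $V_v$ for each vertex $v$. By construction there are morphisms
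$$
u_{a,i}=z_a/\tau^i\colon\mathcal Y\to\nP^1,\qquad\delta_{ab}=[z_az_b:z_a:z_b:\tau^{s+1}]\colon\mathcal Y\to\nP^3.
$$
Put
$$
\sL_i:=\bigotimes_au_{a,i}^*\sO(1),\qquad\sL:=\sL_1\otimes\dots\otimes\sL_s,\qquad\mathscr D:=\sL_0\otimes\sL_{s+1}\otimes\bigotimes_{a<b}\delta_{ab}^*\sO(1).
$$
On a general fiber, $\sL$ has degree $s$ and $\mathscr D$ has degree $n+1$ in each variable.

\emph{Step 2: the components.} For a vertex $v$, put $I_i=\{a\mid v_a=i\}$. If $v_a<v_b$, then $\min(v_a+v_b,v_a,v_b,s+1)$ is linear near $v$. So the fan of $V_v$ is a product, and $V_v=\prod_iV_{(i)}$, where $V_{(i)}$ involves only the coordinates in $I_i$. The two end factors $V_{(0)}$ and $V_{(s+1)}$ depend only on $I_0$ and $I_{s+1}$, and $\mathscr D$ is ample on them.

Let $1\leq i\leq s$ and $I_i\neq\emptyset$. The fan of $V_{(i)}$ is cut out by the hyperplanes $v_a=i$ and $v_a=v_b$, for $a,b\in I_i$. Dividing by the diagonal $\mathbb G_m$ maps $V_{(i)}$ onto the Losev--Manin space $\overline L_{I_i}$, which is the toric variety of the hyperplanes $v_a=v_b$. This map is the universal chain of rational curves with marked points indexed by $I_i$ \cite{LM}. The maps $u_{a,i}$ with $a\in I_i$ make it a flat family of marked chains, with relatively ample bundle $\sO(1)=\sL_i$. The maps $\delta_{ab}$ with $a,b\in I_i$ restrict to the ratios $[z_a:z_b]$, and together they define an ample line bundle on $\overline L_{I_i}$.

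Altogether we obtain a morphism
$$
q\colon V_v\longrightarrow T_v:=V_{(0)}\times V_{(s+1)}\times\prod_{1\leq i\leq s,\ I_i\neq\emptyset}\overline L_{I_i}
$$
as in Lemma \ref{lem:family}. Here $\sL|_{V_v}=\sO_{V_v}(1)$, and $\mathscr D|_{V_v}$ is the pullback of an ample line bundle on $T_v$.

Ordering the components gives a filtration of $\sO_{\mathcal Y_0}$. Its quotients are ideal sheaves, in the various $V_v$, of reduced unions of torus orbit closures. Tensor these quotients with $\mathscr E_J:=\bigotimes_{a\in J}u_{a,0}^*\sO(1)$, where $J\subseteq\{1,\dots,n\}$, and call the results $\sN$. \emph{Only finitely many collections $(V_v\to T_v,\mathscr D|_{V_v},\sN)$ occur up to isomorphism, even as $s$ varies.}

\emph{Step 3: the vanishing.} Let $P=(P_{ij})_{1\leq i<j\leq s}$ be a configuration with $|P_{ij}|\leq N^2$. To each $(c,c')\in P_{ij}$ we associate the pair of points $(\tau^ic,\tau^jc')$. The complex \eqref{eq:koszul} for these pairs extends to $\mathcal Y$ as
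$$
\sG:=\bigotimes_{i<j}\ \bigotimes_{(c,c')\in P_{ij}}K\Big(\prod_a(u_{a,i}-c),\ \prod_a(u_{a,j}-c')\Big).
$$
If $a\notin I_i$, then $u_{a,i}$ is identically $0$ or $\infty$ on $V_v$. Hence $\sG|_{V_v}$ is quasi-isomorphic to $\sG_{P_v}$, where $P_v$ consists of the lists $P_{ij}$ with $I_i$ and $I_j$ nonempty.

Put $x=\lambda_n+\eps/3$. Fix $N>3/\eps$ so that Lemma \ref{lem:family} applies to all the collections of Step 2, and put $t=\lceil xN\rceil$. There are finitely many possibilities for these collections and for the lengths of the lists in $P_v$. Choose one general configuration in each case, and apply Serre vanishing on $T_v$. We obtain an integer $\kappa\geq0$, \emph{independent of $s$}, such that
$$
H^{>0}(V_v,\sN\otimes\sG_{P_v}\otimes\sL^t\otimes\mathscr D^\kappa)=0
$$
for the chosen configurations, and hence for general ones. For a general $P$, the filtration gives $H^{>0}(\mathcal Y_0,\sG\otimes\sL^t\otimes\mathscr D^\kappa\otimes\mathscr E_J)=0$ for every $J$.

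Now take the least $s$ with $\binom s2N^2\geq g$, and choose lists of total length $g$. By semicontinuity, $g$ general pairs satisfy $H^{>0}(\sI_n(e_1,\dots,e_n))=0$ whenever all $e_a\in\{e,e+1\}$, where
$$
e=st+\kappa(n+1)\leq(x+1/N)\sqrt{2g}+O(1).
$$
The sequences $0\to\sO(-2\be_a)\to\sO(-\be_a)^{\oplus2}\to\sO\to0$ extend the vanishing to all $e_a\geq e$. This proves (1).

\medskip

(2) We may assume that $x:=\lambda_n-\eps/3$ is positive. Fix a large $N$ and put $t=\lfloor xN\rfloor$. Use the pairs $(\tau^ic,\tau^jc')$ coming from general lists $P_{ij}$ of length $N^2$ for $1\leq i<j\leq s$, together with general lists $P_{ii}$ of length $(t+1)^2$. Suppose that a nonzero polynomial over $\Bbbk(\tau)$, of degree at most $st$ in each variable, vanishes on the corresponding $W_n$.

The maps $z/\tau,\dots,z/\tau^s$ degenerate $\nP^1$ to a chain of $s$ lines. Take the $n$-fold fiber product of this degeneration. After multiplication by a power of $\tau$, our polynomial has a nonzero limit on some component of the special fiber, indexed by $v\in\{1,\dots,s\}^n$. The limit has degree at most $t$ in each $u_a=z_a/\tau^{v_a}$. It vanishes whenever $a\neq b$, $v_a\leq v_b$ and $(u_a,u_b)\in P_{v_av_b}$. If two of the $v_a$ are equal to $i$, then the list $P_{ii}$ forces the limit to be zero. If the $v_a$ are distinct, then Lemma \ref{lem:independent}(2) with $w=(\lambda_n,\dots,\lambda_n)$ does so.

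Hence there is no such polynomial, and the same is true for general pairs. Take the largest $s$ with $\binom s2N^2+s(t+1)^2\leq g$. Then $st\geq(x-1/N)\sqrt{2g}-O(1)$, which proves (2).
\end{proof}

\section{Cohomology of secant sheaves on general curves}\label{sec:vanishing}

\noindent We now turn Theorem \ref{thm:postulation} into a vanishing theorem on symmetric products. From here on, $\deg L=g+r$ and $\rho=r/\sqrt{2g}$.

Let $X$ be a nodal curve with a line bundle $L$, and put $H=H^0(L)$. Let $\sfA_m\subseteq H^{\otimes m}$ be the space of symmetric tensors vanishing on the diagonals of $X^m$. Thus $\sfA_0=\Bbbk$ and $\sfA_1=H$. Let $\sfT_m\subseteq H^0(L^2)\otimes\sfA_{m-1}$ consist of the tensors that lie in the square of the ideal of the diagonal of the first two factors. For $m=1$ this is no condition. Multiplying the first two factors gives a map
$$
\varphi_m\colon H\otimes\sfA_m\longrightarrow\sfT_m,\qquad\varphi_m(f)(z_1,\dots,z_m)=f(z_1,z_1,z_2,\dots,z_m).
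$$
It lands in $\sfT_m$ because the transposition acts by $-1$ on $I_\Delta/I_\Delta^2$, so that a symmetric section of $I_\Delta$ lies in $I_\Delta^2$. When $X$ is smooth, \eqref{eq:identities} identifies $\varphi_m$ with the multiplication map
\begin{equation}\label{eq:mult}
H^0(L)\otimes H^0(A_{m,L})\longrightarrow H^0(E_{m,L}\otimes A_{m,L}).
\end{equation}

Let $X_0$ be the union of $\Gamma=\nP^1$ and $g$ disjoint lines $\Gamma_j$, where $\Gamma_j$ meets $\Gamma$ at the general points $x_j$ and $y_j$. Let $L_0$ have degree $r$ on $\Gamma$ and degree $1$ on each $\Gamma_j$. Then $X_0$ has arithmetic genus $g$, and $H^1(L_0)=H^1(L_0^2)=0$.

We identify $H^0(L_0)$ with the polynomials $s$ of degree at most $r$. In suitable homogeneous coordinates, $s$ restricts to $us(x_j)+vs(y_j)$ on $\Gamma_j$. Put $\Delta_m=\prod_{1\leq a<b\leq m}(z_a-z_b)$. On $X_0$ we then have
\begin{equation}\label{eq:A0}
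\sfA_m=\Delta_m^2\cdot H^0(\nP^m,\sI_m(r-2m+2)).
\end{equation}
Here $\nP^m$ is the symmetric product of $\Gamma$, on which $\Phi(c)$ is a linear form. We define $\sI_m$ on $\nP^m$ and on $\nP^1\times\nP^{m-1}$ by the product in \eqref{eq:koszul}. These sheaves pull back to $\sI_m$ on the finite flat cover $(\nP^1)^m$. So Theorem \ref{thm:postulation} applies to them as well.

\begin{lemma}\label{lem:nodal}
Fix $m\geq1$ and $\eps>0$. If $g$ is large and $\rho\geq\lambda_{m+1}+\eps$, then $\varphi_m$ is surjective on $X_0$.
\end{lemma}

\begin{proof}
Take $G\in\sfT_m$. We first lift its restriction to $\Gamma^m$. In the first two variables, $G$ has bidegree $(2,1)$ on $\Gamma_j\times\Gamma_j$ and vanishes doubly on the diagonal. So it is zero there. Together with the conditions defining $\sfA_{m-1}$, this shows that $G|_{\Gamma^m}$ vanishes on $W_m$. It is also divisible by $\Delta_m^2$. The quotient is thus a section of the restriction of $\sO(r)\boxtimes\sI_m(r-2m+2)$ to the universal divisor $D_m\subseteq\nP^1\times\nP^m$. This divisor is flat over $\nP^m$ and has bidegree $(m,1)$. By Theorem \ref{thm:postulation},
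$$
H^1\big(\sO(r-m)\boxtimes\sI_m(r-2m+1)\big)=0.
$$
So the section extends. After subtracting an element of the image of $\varphi_m$, we may assume that $G|_{\Gamma^m}=0$.

Now $G=\sum_j\theta_j\otimes G_j$. Here $G_j\in\sfA_{m-1}$, and $\theta_j\in H^0(L_0^2)$ equals $uv$ on $\Gamma_j$ and is zero elsewhere. Near a node on $\Gamma_j$, write $X_0=\{\alpha\theta=0\}$, with $\alpha$ a coordinate on $\Gamma$ and $\theta=\theta_j$. The condition defining $\sfT_m$ says that $\theta G_j=0$ and $\theta\,dG_j=0$ in the first variable of $G_j$. Since $\theta\,d\alpha\neq0$ in $\Omega^1_{X_0}$, the polynomial $G_j$ vanishes doubly at the node. By symmetry,
$$
G_j=\Delta_{m-1}^2\,\Phi(x_j)^2\,\Phi(y_j)^2\,h_j\quad\text{with}\quad h_j\in H^0(\nP^{m-1},\sI'_{m-1}(r-2m)).
$$
The prime means that the $j$-th pair is omitted.

It remains to lift $\theta_j\otimes G_j$ for a fixed $j$. On $\nP^1\times\nP^m$, with first coordinate $z_0$ and with $\Phi$ formed from $z_1,\dots,z_m$, put
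$$
\mathscr J:=\sI'_{m+1}\cdot\big(\Phi(x_j),\ (z_0-y_j)\Phi(y_j)\big),\qquad\Pi:=\{z_0=x_j,\ \Phi(y_j)=0\}\cong\nP^{m-1}.
$$
On $(\nP^1)^{m+1}$, the ideal $\mathscr J$ defines the reduced union of the components of $W_{m+1}$ not lying over $\Pi$. Restriction to $\Pi$ therefore gives an exact sequence
$$
0\longrightarrow\sI_{m+1}\longrightarrow\mathscr J\longrightarrow\Phi(x_j)\cdot\sI'_{m-1}\longrightarrow0.
$$
By Theorem \ref{thm:postulation}, $H^1(\sI_{m+1}(r-m,r-2m+1))=0$. So there is a section $h$ of $\mathscr J(r-m,r-2m+1)$ with $h|_\Pi=\Phi(x_j)h_j$. Set
$$
f:=\prod_{a=1}^m(z_0-z_a)\cdot\Delta_m^2\cdot h.
$$
Then $f\in H\otimes\sfA_m$ by \eqref{eq:A0}, and $\varphi_m(f)$ vanishes on $\Gamma^m$. The coefficient of $\theta_i$ in $\varphi_m(f)$ is $f(x_i,y_i,\,\cdot\,)+f(y_i,x_i,\,\cdot\,)$. Since $h$ lies in $\mathscr J$, all these terms vanish except
$$
f(x_j,y_j,\,\cdot\,)=\pm(x_j-y_j)\,G_j.
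$$
So a multiple of $f$ is the required lift.
\end{proof}

\begin{lemma}\label{lem:smoothing}
Under the same hypotheses, consider a smoothing of $(X_0,L_0)$ over a discrete valuation ring. Then $\varphi_m$ is surjective on the generic fiber, and $\sfA_{m+1}$ has the same dimension on both fibers.
\end{lemma}

\begin{proof}
The sections of $L$ and $L^2$ form free modules $\mathcal H$ and $\mathcal H_2$, compatibly with base change. Let $\mathcal A_m\subseteq\mathcal H^{\otimes m}$ and $\mathcal T_m\subseteq\mathcal H_2\otimes\mathcal H^{\otimes(m-1)}$ be the saturated submodules whose generic fibers are $\sfA_m$ and $\sfT_m$. Their reductions are subspaces of $\sfA_m(X_0)$ and $\sfT_m(X_0)$. For $\mathcal T_m$ this uses the flatness of $\sO/I_\Delta^2$ over the base, which holds because the relative differentials of a nodal family are flat.

By induction on $m$, the reduction of $\mathcal A_m$ is all of $\sfA_m(X_0)$. By Lemma \ref{lem:nodal} and Nakayama's lemma, $\mathcal H\otimes\mathcal A_m\to\mathcal T_m$ is surjective, so its kernel commutes with base change. An element of $\sfA_{m+1}(X_0)$ lies in the kernel of $\varphi_m$, and hence lifts to a tensor vanishing on all diagonals. The symmetrization of this lift belongs to $\mathcal A_{m+1}$.
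\end{proof}

For the induction through tangent cones, the vanishing must hold for all subsheaves of $L$ of bounded colength, and not only for general ones.

\begin{theorem}\label{thm:vanishing}
Fix $m\geq1$, $b\geq0$ and $\eps>0$. Let $g$ be large and let $(C,L)$ be general. For every line bundle $L'\subseteq L$ of colength at most $b$ and every $\ell\geq0$, one has the following:
\begin{enumerate}
\item $H^{>0}(C_m,S^\ell E_{m,L'}\otimes A_{m,L'})=0$ if $\rho\geq\lambda_m+\eps$.
\item $H^{>0}(C_m,M_{m,L'}\otimes S^\ell E_{m,L'}\otimes A_{m,L'})=0$ if $\rho\geq\lambda_{m+1}+\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $r$ grows with $g$, every subsheaf of $L$ of bounded colength is $m$-nonspecial. On $\nP(E_{m,L'})$ there are $2m$ sections of $\sO(1)$ without common zeros. Their Koszul complex reduces the theorem to $\ell<2m$. So we may let the lower bound on $g$ depend on $\ell$.

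We prove a more general statement. Let $L',L'',L_1,\dots,L_\ell\subseteq L$ have colength at most $b$, with $L'\subseteq L''$, and put
$$
\sF=E_{m,L_1}\otimes\dots\otimes E_{m,L_\ell}\otimes A_{m,L'}.
$$
We claim, for all $b$ and $\ell$, that
\begin{itemize}
\item[$(\mathrm a_m)$] $H^{>0}(\sF)=0$ if $\rho\geq\lambda_m+\eps$;
\item[$(\mathrm b_m)$] $H^{>0}(M_{m,L''}\otimes\sF)=0$ if $\rho\geq\lambda_{m+1}+\eps$.
\end{itemize}
These are open conditions on $(C,L)$, because the subsheaves form proper families. We use induction on $m$. On the point $C_0$ there is nothing to prove.

\emph{Step 1: reduction to $\ell=0$.} Write the bundle in question as $E_{m,L_\ell}\otimes\sG$. By \eqref{eq:identities}, \eqref{eq:E} and induction on $m$, we have $H^{>0}(\sG|_{X_p})=0$ for all $p\in C$. So the direct image of $\sigma_m^*\sG$ on $C$ is a vector bundle $\mathscr W$ with fibers $H^0(\sG|_{X_p})$, and
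$$
H^i(C_m,E_{m,L_\ell}\otimes\sG)=H^i(C,L_\ell\otimes\mathscr W).
$$
By induction on $\ell$, with $L'(-p)$ in place of $L'$, we have $H^1(\sG(-X_p))=0$. Hence $\mathscr W$ is globally generated. Since $H^1(L_\ell)=0$, we get $H^1(L_\ell\otimes\mathscr W)=0$.

For $\ell=0$, statement $(\mathrm a_m)$ follows from $(\mathrm b_{m-1})$ and Lemma \ref{lem:A}(2). By $(\mathrm a_m)$ and \eqref{eq:M}, statement $(\mathrm b_m)$ reduces to the case $L''=L'$.

\emph{Step 2: the case $L'=L$.} The stack of nodal curves with a line bundle is smooth. Its open part parametrizing smooth curves, of given genus and degree, is dense and irreducible. So we can smooth $(X_0,L_0)$ in such a way that the generic fiber is $m$-nonspecial and satisfies $(\mathrm a_m)$ for $\ell\leq1$. By Lemma \ref{lem:smoothing}, the map \eqref{eq:mult} is surjective on that fiber. Therefore $H^{>0}(M_{m,L}\otimes A_{m,L})=0$ there, and hence for a general pair.

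\emph{Step 3: arbitrary $L'$.} Fix a general $C$. Call a line bundle $L'$ \emph{bad} if $(L'\boxtimes A_{m,L'})(-D_m)$ has higher cohomology. By Step 2, a general line bundle of degree at least $\deg L-2b$ is not bad.

Let $L$ be general and let $L'\subseteq L$ have colength less than $2b$. By \eqref{eq:M} and restriction to $X_p$, the bundle $M_{m,L'}\otimes A_{m,L'}$ has a filtration with quotients
$$
M_{m,L'(-p)}\otimes A_{m,L'(-p)},\qquad M_{m-1,L'(-2p)}\otimes A_{m-1,L'(-2p)},\qquad A_{m,L'(-p)}.
$$
The last two have no higher cohomology, by $(\mathrm b_{m-1})$ and $(\mathrm a_m)$. So if $L'$ is bad, then $L'(-p)$ is bad for every $p\in C$.

Suppose that a general $L$ has a bad subsheaf of colength $c\leq b$. These subsheaves contain an irreducible family $\mathcal B\subseteq\Pic(C)$ of dimension at least $g-c$, and every member of $\mathcal B-C_c$ is bad. Since $C$ generates its Jacobian, subtracting $C$ raises the dimension of any irreducible set that is not dense. Thus $\mathcal B-C_c$ is dense in $\Pic^{\deg L-2c}(C)$. This contradicts Step 2.
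\end{proof}

\begin{corollary}\label{cor:chi}
Fix $n\geq2$ and $\eps>0$, and let $g$ be large. Write $[z^n]$ for the coefficient of $z^n$.
\begin{enumerate}
\item For every $L$ of degree $g+r$,
$$
\chi(A_{n,L})=[z^n]\,\frac{(1-z^2)^g}{(1-z)^{r-2n+3}}.
$$
As $g\to\infty$, this equals $\frac{r^n}{n!}\big(\rho^{-n}\He_n(\rho)+o(1)\big)$, uniformly for $\rho\geq\eps$.
\item If $(C,L)$ is general and $0<\rho\leq\lambda_n-\eps$, then $H^0(A_{n,L})=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Both sides are polynomials in $r$, so we may take $r$ large. Theorem \ref{thm:vanishing}, Lemma \ref{lem:smoothing} and \eqref{eq:A0} then give $\chi(A_{n,L})=\chi(\nP^n,\sI_n(r-2n+2))$. Let $z$ be the class of a hyperplane in the Grothendieck ring of $\nP^n$. By \eqref{eq:koszul}, the class of $\sI_n$ is $(1-z^2)^g$. Also $\chi(z^i\cdot\sO(e))=[z^{n-i}](1-z)^{-e-1}$. This proves the formula. Its leading part is $[z^n]e^{rz-gz^2}=(2g)^{n/2}\He_n(\rho)/n!$.

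(2) By Theorem \ref{thm:postulation}(2), we have $\sfA_n(X_0)=0$. The dimension of $\sfA_n$ is upper semicontinuous in a smoothing.
\end{proof}

\section{Singularities and equations of secant varieties}\label{sec:secant}

\noindent We first treat the degrees above the threshold. The outline is that of \cite[Section 3]{ENP2}, with Theorem \ref{thm:vanishing} as the input.

\begin{proposition}\label{prop:positive}
Fix $k,b\geq0$ and $\eps>0$. Let $g$ be large, and let $(C,L)$ be general with $\rho\geq\lambda_{k+2}+\eps$. Let $L'\subseteq L$ be any line bundle of colength at most $b$, and put $\Sigma_k=\Sigma_k(C,L')$.
\begin{enumerate}
\item The coordinate ring of $\hS_k$ is $R_k(L')$. The ideal of $\hS_{k-1}$ in it is $Q_k(L')$, and this ideal is generated in degree $k+1$.
\item $\hS_k$ is normal, Cohen--Macaulay and Du Bois, and $\reg(\sO_{\Sigma_k})=2k+2$.
\end{enumerate}
\end{proposition}

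\begin{proof}
We use induction on $k$, for all $b$ at once, and we drop the indices $k+1$ and $L'$.

(1) By Theorem \ref{thm:vanishing}(2), the first map in
$$
H^0(L')\otimes H^0(S^\ell E\otimes A)\longrightarrow H^0(E\otimes S^\ell E\otimes A)\longrightarrow H^0(S^{\ell+1}E\otimes A)
$$
is surjective. The second is split surjective. So $Q_k$ is generated by $H^0(A)$ over $S:=\Sym H^0(L')$. By Lemma \ref{lem:A}(1), these generators come from $S$. Since $S\to R_{k-1}$ is surjective by induction, \eqref{eq:QR} shows that $S\to R_k$ is surjective. This proves (1) and the normality of $\hS_k$.

(2) By Theorem \ref{thm:vanishing}(1), the complex $R\hb_*\sO(-\hZ)$ is the ideal sheaf of $\hS_{k-1}$ in $\hS_k$. Likewise,
\begin{equation}\label{eq:DB}
R\beta_*\sO_B(-Z)\simeq I_{\Sigma_{k-1}/\Sigma_k}.
\end{equation}
The varieties $\hB$, $\hZ$ and $\hS_{k-1}$ are Du Bois. By the criterion of Koll\'ar--Kov\'acs \cite[Theorem 1.6]{KK}, so is $\hS_k$, and the same argument applies to $\Sigma_k$. From \eqref{eq:DB}, Theorem \ref{thm:vanishing}(1) and induction, we also get $H^{>0}(\sO_{\Sigma_k}(\ell))=0$ for $\ell>0$. This finishes the case $k=0$, so let $k\geq1$.

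By Lemma \ref{lem:cone} and induction for the bundles $L'(-2\xi)$, the variety $\Sigma_k$ is Cohen--Macaulay. Kodaira vanishing holds on projective Cohen--Macaulay Du Bois varieties \cite[9.12 and 12.10]{Kollar}. Hence $H^i(\sO_{\Sigma_k}(\ell))=0$ for $i\leq2k$ and $\ell<0$. By Serre duality, the cone is Cohen--Macaulay once we show that
\begin{equation}\label{eq:omega}
H^i(\omega_{\Sigma_k})=0\quad\text{for }1\leq i\leq2k.
\end{equation}

Apply Grothendieck duality to \eqref{eq:DB}. Since $\Sigma_k$ and $\Sigma_{k-1}$ are Cohen--Macaulay, the sheaves $R^i\beta_*\omega_B(Z)$ are $\omega_{\Sigma_k}$ for $i=0$, $\omega_{\Sigma_{k-1}}$ for $i=1$, and zero otherwise. By the K\"unneth formula, the group $H^i(\omega_B(Z))=H^i(T_{k+1}(\omega_C))$ is $S^{k+1-i}H^0(\omega_C)$ for $i\leq1$ and is zero otherwise. So the Leray spectral sequence gives $H^0(\omega_{\Sigma_k})=S^{k+1}H^0(\omega_C)$, isomorphisms $H^i(\omega_{\Sigma_k})\cong H^{i-2}(\omega_{\Sigma_{k-1}})$ for $i\geq3$, and an exact sequence
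$$
0\longrightarrow H^1(\omega_{\Sigma_k})\longrightarrow S^kH^0(\omega_C)\stackrel{\psi}{\longrightarrow}H^0(\omega_{\Sigma_{k-1}})\longrightarrow H^2(\omega_{\Sigma_k})\longrightarrow0.
$$
The fiber of $\beta$ over a general point of $\Sigma_{k-1}$ is $\xi+C$, with $\xi\in C_k$ general. The class in $H^1(\omega_B(Z))$ given by $f\in S^kH^0(\omega_C)$ restricts on this fiber to $f(\xi)$ times a generator of $H^1(\omega_C)$. Thus $\psi$ is injective. By induction its target has the same dimension as its source, so $\psi$ is bijective. Now \eqref{eq:omega} follows by induction. Finally, $H^{2k+1}(\sO_{\Sigma_k})$ is dual to $S^{k+1}H^0(\omega_C)\neq0$, which gives the regularity.
\end{proof}

We record a numerical consequence. For fixed $n\geq1$, large $g$, and any $L$ of degree $g+r$,
\begin{equation}\label{eq:sum}
\sum_{m=1}^n\chi(C_m,S^{n-m}E_{m,L}\otimes A_{m,L})=\binom{r+n}{n}.
\end{equation}
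Indeed, both sides are polynomials in $r$. For large $r$, both compute the dimension of $R_{n-1}(L)_n=S^nH^0(L)$, by Proposition \ref{prop:positive}(1) and Theorem \ref{thm:vanishing}(1).

\begin{theorem}\label{thm:locus}
Fix $1\leq j\leq k+1$ and $\eps>0$. Let $g$ be large, and let $(C,L)$ be general with
$$
\lambda_j+\eps\leq\rho\leq\lambda_{j+1}-\eps.
$$
Then the non-normal locus and the non-Cohen--Macaulay locus of $\hS_k$ are both equal to $\hS_{k-j}$. For $j=1$, the lower bound on $\rho$ may be replaced by $r\geq4k+3$.
\end{theorem}

\begin{proof}
Outside $\hS_{k-j}$, the fibers of $\hb$ are symmetric products $C_{j'}$ with $j'<j$. At these points $\hS_k$ is normal and Cohen--Macaulay, by Lemma \ref{lem:cone} and Proposition \ref{prop:positive}. Since $\hS_k$ is smooth in codimension one, it is normal wherever it is Cohen--Macaulay. The non-normal locus is closed. So it remains to prove non-normality at a point $v$ whose divisor $\xi$ has degree $k+1-j$.

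Put $L'=L(-2\xi)$ and $H'=H^0(L')$. We know that $\Sym H'\to R_i(L')$ is surjective for $i\leq j-2$, and that
\begin{equation}\label{eq:window}
H^{>0}(S^\ell E_{m,L'}\otimes A_{m,L'})=0\quad\text{for }1\leq m\leq j\text{ and }\ell\geq0.
\end{equation}
For $j=1$, these facts only require $L'$ to be effective and nonspecial. By \eqref{eq:QR} and \eqref{eq:sum},
$$
\dim R_{j-1}(L')_{j+1}=\dim S^{j+1}H'-\chi(A_{j+1,L'}).
$$
By interlacing, $\He_{j+1}$ is negative on $(\lambda_j,\lambda_{j+1})$. So $\chi(A_{j+1,L'})<0$ by Corollary \ref{cor:chi}. For $j=1$ one has directly $\chi(A_{2,L'})\leq\binom r2-g<0$. Hence some element $f\in R_{j-1}(L')_{j+1}$ does not come from $S^{j+1}H'$. By \eqref{eq:QR} we may take $f$ in $Q_{j-1}(L')$. Thus $f=f_0\,\zeta_{j,L'}$ with $f_0\in H^0(E_{j,L'}\otimes A_{j,L'})$.

We claim that $f$ lies in the subring $\operatorname{gr}\Lambda_v$ of \eqref{eq:gr}. Let $F=\xi+C_j$ be the fiber over $v$, and recall that $\pi^*A_{k+1,L}|_F=A_{j,L'}$. Consider a point $\xi+D'$ of $F$ with $D'$ reduced and disjoint from $\xi$. Near it, $\zeta_{k+1,L}$ is a unit times the product of the $j$ fiber coordinates belonging to the points of $D'$. So $\zeta_{k+1,L}$ vanishes to order $j$ along $F$, and its leading form is $\zeta_{j,L'}$ times a rational function on $F$. As $\zeta_{j,L'}$ is a nowhere vanishing section of a vector bundle, this function is regular. It is therefore a nonzero constant.

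View $f_0$ as a section of $I_F/I_F^2\otimes\pi^*A_{k+1,L}$. By \eqref{eq:window} and Lemma \ref{lem:geometry}, the groups $H^1(F,S^\ell N^*_{F/\hB}\otimes A_{j,L'})$ all vanish. So $f_0$ lifts to the formal neighborhood of $F$. Multiplying the lift by $\zeta_{k+1,L}$ and rescaling gives an element of $\Lambda_v$ with leading form $f$. This proves the claim.

If $\hS_k$ were normal at $v$, this element would be the image of a power series. By Lemma \ref{lem:A}(1), the map \eqref{eq:gr} is injective in degrees at most $j$. So the power series would have no terms in those degrees, and its term of degree $j+1$ would map to $f$. Setting the variables $t_a$ equal to zero, we would get that $f$ comes from $S^{j+1}H'$. This is a contradiction.
\end{proof}

To exclude Cohen--Macaulayness when $\rho$ is close to one of $\lambda_2,\dots,\lambda_{k+1}$, we use an obstruction that needs no vanishing theorem.

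\begin{lemma}\label{lem:obstruction}
Let $k\geq1$, let $g$ be large, and let $L$ be $(2k+2)$-nonspecial. If $\Sigma_k$ is arithmetically Cohen--Macaulay, then $h^0(A_{k+2,L})=\chi(A_{k+2,L})$.
\end{lemma}

\begin{proof}
The variety $\Sigma_k$ is normal, and $\omega_{\Sigma_k}=\bigcup_a\beta_*\omega_B(aZ)$. The fibers $\xi+C$ over $\Sigma_{k-1}\setminus\Sigma_{k-2}$ cover a dense open subset of $Z$. On them, $\omega_B(aZ)$ restricts to $\omega_C\otimes L(-2\xi)^{1-a}$, which has no sections for $a\geq2$. So $\beta_*(\omega_B(aZ)|_Z)=0$ for $a\geq2$, and therefore
$$
\omega_{\Sigma_k}=\beta_*\omega_B(Z).
$$
Since $(B,Z)$ is log canonical, $\omega_{\Sigma_k}$ is also the direct image of $\omega_Y(G)$, for a log resolution $Y\to\Sigma_k$ factoring through $B$ with reduced exceptional divisor $G$. A normal Cohen--Macaulay variety with this property is Du Bois \cite[Theorem 1.1]{KSS}.

Since $B$ and $Z$ are Du Bois, the descent triangle for the Du Bois complex gives
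$$
\chi(\underline\Omega^0_{\Sigma_k}(\ell))=\chi(\sO_B(\ell)(-Z))+\chi(\underline\Omega^0_{\Sigma_{k-1}}(\ell)).
$$
The same identity holds for the lower secant varieties. Summing and using \eqref{eq:sum}, we find
$$
\chi(\sO_{\Sigma_k}(k+2))=\binom{r+k+2}{k+2}-\chi(A_{k+2,L}).
$$
The top cohomology of $\sO_{\Sigma_k}(k+2)$ is dual to $H^0(\pi^*T_{k+1}(\omega_C)\otimes\sO_B(-k-2))=0$. As $\Sigma_k$ is arithmetically Cohen--Macaulay, the left side is therefore the dimension of its coordinate ring in degree $k+2$. We conclude by Lemma \ref{lem:A}(1).
\end{proof}

We are ready to prove the dichotomy stated in the introduction.

\begin{theorem}\label{thm:main}
Fix $k\geq0$ and $\eps>0$. There is a number $g_0$ with the following property. Let $C$ be a general curve of genus $g\geq g_0$, and let $L$ be a general line bundle of degree $g+r$ with $r\geq4k+3$.
\begin{enumerate}
\item If $r\geq(\lambda_{k+2}+\eps)\sqrt{2g}$, then $\Sigma_k\subseteq\nP^r$ is projectively normal and arithmetically Cohen--Macaulay, its affine cone is Du Bois, and $\reg(\sO_{\Sigma_k})=2k+2$. Moreover,
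$$
h^0(\nP^r,I_{\Sigma_k}(k+2))=[z^{k+2}]\,\frac{(1-z^2)^g}{(1-z)^{r-2k-1}}>0.
$$
\item If $r\leq(\lambda_{k+2}-\eps)\sqrt{2g}$, then $\Sigma_k\subseteq\nP^r$ is not arithmetically Cohen--Macaulay, and it lies on no hypersurface of degree $k+2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:A}(1), we have $H^0(I_{\Sigma_k}(k+2))=H^0(A_{k+2,L})$. So the assertions about equations follow from Theorem \ref{thm:vanishing}(1) and Corollary \ref{cor:chi}. The rest of (1) is Proposition \ref{prop:positive}.

It remains to prove the first assertion of (2). By Schur's theorem \cite{Schur1,Schur2}, the polynomials $\He_n$ for even $n\geq4$ and $\He_n/x$ for odd $n\geq3$ are irreducible over $\mathbb Q$. Together with interlacing, this gives $\He_{k+2}(\lambda_j)\neq0$ for $2\leq j\leq k+1$. Choose $0<\eps'\leq\min(\eps,1/2)$ so that $\He_{k+2}$ has no zero on any of the intervals $[\lambda_j-\eps',\lambda_j+\eps']$, $2\leq j\leq k+1$.

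If $\rho$ lies in one of these intervals, then $h^0(A_{k+2,L})=0\neq\chi(A_{k+2,L})$ by Corollary \ref{cor:chi}, and Lemma \ref{lem:obstruction} applies. Otherwise Theorem \ref{thm:locus} applies with $\eps'$ in place of $\eps$.
\end{proof}

\begin{corollary}
In the situation of Theorem \ref{thm:main}, suppose that $r\geq(\lambda_{k+3}+\eps)\sqrt{2g}$ and that $g$ is large. Then the ideal of $\Sigma_k$ is generated in degree $k+2$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:positive}(1), the module $I(\Sigma_k)/I(\Sigma_{k+1})$ is generated in degree $k+2$. A form in $I(\Sigma_{k+1})$ vanishes on the lines joining $\Sigma_k$ to $C$, so its partial derivatives lie in $I(\Sigma_k)$. By Euler's formula, $I(\Sigma_{k+1})\subseteq H^0(L)\cdot I(\Sigma_k)$. Now apply Nakayama's lemma.
\end{proof}

\begin{example}
Take $k=1$, and write $r=c\sqrt g$ with $g$ large and $c$ bounded away from $\sqrt2$ and $\sqrt6$. If $c<\sqrt2$ and $r\geq7$, then $\Sigma_1$ is non-normal exactly along $C$. If $\sqrt2<c<\sqrt6$, then $\Sigma_1$ is normal and Cohen--Macaulay, but it is not projectively normal and it lies on no cubic. If $c>\sqrt6$, then $\Sigma_1$ is projectively normal and arithmetically Cohen--Macaulay, and it lies on exactly $\binom{r-1}3-g(r-3)$ independent cubics.
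\end{example}

\end{document}
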